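\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{question}[thm]{Question}

\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\operatorname{R}}
\newcommand{\mc}{\operatorname{L}}
\newcommand{\mm}[1]{\langle #1\rangle}

\title{Tensor rank is far from additive under direct sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank $\R(T)$ of a tensor $T$ of order $d$ is the least number of products of $d$ linear forms whose sum is $T$. The direct sum $T_1\oplus T_2$ is the sum of copies of $T_1$ and $T_2$ written in disjoint variables.

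Strassen conjectured in 1973 that $\R(T_1\oplus T_2)=\R(T_1)+\R(T_2)$. Shitov gave a counterexample, but it remained possible that rank is additive up to a constant factor, so that $s$ copies of a tensor always cost $\Omega(s)$ times as much as one.

We show that even this is false, over every field and in every order $d\ge3$. A typical tensor $T$ of large enough dimension satisfies $\R(T^{\oplus s})\le s^{1/(d-1)+o(1)}\R(T)$. It follows that the ratio $\R(T_1\oplus T_2)/(\R(T_1)+\R(T_2))$ can be below $0.708$ in order three, and comes arbitrarily close to the trivial limit $\frac12$ as the order grows. We also disprove the direct sum conjecture for multiplicative complexity.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $\F$ be a field. A \emph{tensor of order $d$} is a $d$-linear form $T$ on a product of $d$ finite-dimensional vector spaces over $\F$. It has \emph{side $n$} if each of these spaces is $\F^n$. Its \emph{rank} $\R(T)$ is the least $r$ such that $T$ is a sum of $r$ products of $d$ linear forms, one on each space. For $d=3$, rank is the standard measure of the number of multiplications needed to evaluate a bilinear map; see \cite{BCS}.

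The \emph{direct sum} $T_1\oplus T_2$ of two tensors of the same order is obtained by writing them in disjoint variables and adding. We write $T^{\oplus s}$ for the direct sum of $s$ copies of $T$. Decomposing the summands separately gives $\R(T_1\oplus T_2)\le\R(T_1)+\R(T_2)$, and Strassen \cite{Str73} conjectured that nothing better is possible:
\begin{equation}\label{eq:add}
\R(T_1\oplus T_2)=\R(T_1)+\R(T_2).
\end{equation}
Many special cases were proved, for example by Feig and Winograd \cite{FW}, by Ja'Ja' and Takche \cite{JT}, and by Buczy\'nski, Postinghel and Rupniewski \cite{BPR}. Sch\"onhage \cite{Sch} showed that the analogue for border rank fails, with a ratio between the two sides tending to $\frac12$. For rank itself, the conjecture stood until Shitov \cite{Shi} found tensors for which the left side of \eqref{eq:add} is strictly smaller than the right.

This raises the problem of how large the saving can be. Setting the variables of one summand to zero shows that
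\begin{equation}\label{eq:trivial}
\R(T_1\oplus T_2)\ge\max\{\R(T_1),\R(T_2)\}\ge\tfrac12\big(\R(T_1)+\R(T_2)\big).
\end{equation}
For many summands, the basic question is whether a direct sum theorem holds up to a constant, that is, whether for some $c=c(d)>0$ we have
\begin{equation}\label{eq:weak}
\R(T^{\oplus s})\ge c\,s\,\R(T)\qquad\text{for all $s$ and all $T$ of order $d$.}
\end{equation}
Inequality \eqref{eq:weak} is compatible with Shitov's counterexample, and to our knowledge it has not been decided in any order $d\ge3$.

We show that \eqref{eq:weak} fails in every order $d\ge 3$, and that the constant $\frac12$ in \eqref{eq:trivial} cannot be improved. Call a tensor of order $d$ and side $n$ \emph{typical} if its rank is at least $n^{d-1}/d$. Almost all tensors are typical (Lemma~\ref{lem:count}).

\begin{thm}\label{T1}
Let $\F$ be any field, $d\ge3$ and $\e>0$. There are tensors $T_1=T_2$ of order $d$ and arbitrarily large rank such that
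\[
\R(T_1\oplus T_2)\le\left(\frac{2^{1/(d-1)}}{2}+\e\right)\big(\R(T_1)+\R(T_2)\big).
\]
\end{thm}

The constant in Theorem~\ref{T1} is $1/\sqrt2$ for $d=3$, and tends to $\frac12$ as $d\to\infty$. It comes from the following bound for many copies.

\begin{thm}\label{T2}
Let $\F$ be any field, $d\ge3$ and $\e>0$. If $s$ is sufficiently large, and $n$ is sufficiently large in terms of $s$, then every tensor $T$ of order $d$ and side $n$ satisfies
\[
\R(T^{\oplus s})\le s^{\frac1{d-1}+\e}\cdot\frac{n^{d-1}}{d}.
\]
In particular, $\R(T^{\oplus s})\le s^{\frac1{d-1}+\e}\,\R(T)$ for every typical $T$.
\end{thm}

If the number of copies is allowed to grow with $n$, the saving per copy is a power of $n$.

\begin{thm}\label{T3}
For every field $\F$ and every $d\ge3$ there is $\delta>0$ with the following property. For each sufficiently large $n$ there is a positive integer $s\le n$ such that every tensor $T$ of order $d$ and side $n$ satisfies $\R(T^{\oplus s})\le s\cdot n^{d-1-\delta}$.
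\end{thm}

The direct sum conjecture has also been studied for other measures. The \emph{multiplicative complexity} $\mc(T)$ of a tensor $T(u,v,w)$ of order three is the least number of products $\ell(u,v)\ell'(u,v)$ of linear forms whose span contains $T(u,v,w)$ for every fixed $w$. Its conjectured additivity is considered in \cite{Bsh,FW}. Since $\mc$ is only known to agree with $\R$ up to a factor of $2$, a strict inequality in \eqref{eq:add} does not transfer to $\mc$, and we know of no earlier counterexample. The \emph{Waring rank} of a complex form of degree $d$ is the least number of $d$th powers of linear forms whose sum is that form. It is additive on monomials \cite{CCG}, and Shitov \cite{Shi2} has announced that it is not additive in general. Constant factors do not affect our argument, so it covers both measures.

\begin{thm}\label{T4}
Let $\mu$ be one of the following:
\begin{enumerate}
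\item[(a)] multiplicative complexity over any field, with $d=3$;
\item[(b)] border rank of complex tensors of order $d\ge3$;
\item[(c)] Waring rank of complex forms of degree $d\ge3$.
\end{enumerate}
Let $\e>0$. For every sufficiently large $s$ there is a nonzero $X$ with $\mu(X^{\oplus s})\le s^{\frac1{d-1}+\e}\mu(X)$. There are also $X$ with $\mu(X)$ arbitrarily large and $\mu(X\oplus X)\le(2^{1/(d-1)}+\e)\,\mu(X)$.
\end{thm}

Our strategy resembles the one used by Behague and Cromwell \cite{BC}, and also by Williams \cite{Wil}, to show that the inversion number of tournaments is far from additive. They make the two summands depend on each other, introduce a nonzero interaction between them, and arrange that the rows for one summand lie in the span of rows already paid for. A counting argument then shows that each summand alone is still almost as expensive as possible. Following them, we aim for the ratio $\frac12$ and obtain lower bounds by counting, but we use equal summands where they use a pair of matrices related by inversion.

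Two ingredients of our upper bounds are borrowed. In order three, our arrangement of cross terms is a version of the coded caching scheme of Maddah-Ali and Niesen \cite{MN}. The variant used for Theorem~\ref{T3} is modelled on the induced matchings of Alon, Moitra and Sudakov \cite{AMS}, whose relevance to caching was observed in \cite{STD}. The second ingredient is fast rectangular matrix multiplication \cite{LR}. Strassen \cite{Str88} used matrix multiplication to bound the rank of Kronecker powers of an arbitrary tensor, but such bounds do not apply to direct sums. Unbounded savings from many copies are known in some other models, including Boolean circuits \cite{Uhl} and extension complexity \cite{Liu}.

Section~\ref{sec:prelim} collects the facts we need about matrix multiplication and about counting tensors. Section~\ref{sec:main} contains the proofs of the four theorems, and Section~\ref{sec:conc} lists some questions that remain.

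\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We fix the field $\F$ and the order $d\ge3$, and put $p=d-1$. We write $[n]=\{1,\dots,n\}$. The $d$ arguments of a tensor are called its \emph{legs}. A tensor $S$ is a \emph{restriction} of $T$ if it is obtained by permuting the legs of $T$ and composing each leg with a linear map. We use the following facts without comment.

\begin{obs}
If $S$ is a restriction of $T$, then $\R(S)\le\R(T)$. If $S$ and $T$ are tensors on the same spaces, then $\R(S+T)\le\R(S)+\R(T)$.
\end{obs}

\subsection{Rectangular Matrix Multiplication}
The matrix multiplication tensor is
\[
\mm{a,b,c}=\sum_{z\in[a]}\sum_{j\in[b]}\sum_{t\in[c]}m_{zj}\,\zeta_{zt}\,y_{jt}.
\]
Under the Kronecker product we have $\mm{a,b,c}\otimes\mm{a',b',c'}=\mm{aa',bb',cc'}$.

A theorem of Sch\"onhage \cite{Sch} states that, over any field and for any $q\ge2$, the tensor $\mm{q,q,1}\oplus\mm{1,1,(q-1)^2}$ has an approximate decomposition of order two with $q^2+1$ terms. By Bini's conversion of approximate decompositions into exact ones \cite{Bini} (see \cite[Chapter 15]{BCS} for both results), this gives
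\begin{equation}\label{eq:sch}
\R\Big(\big(\mm{q,q,1}\oplus\mm{1,1,(q-1)^2}\big)^{\otimes N}\Big)\le(2N+1)^2(q^2+1)^N\qquad\text{for all }N\ge1.
\end{equation}
The next lemma is due to Lotti and Romani. We include its deduction from \eqref{eq:sch} for completeness.

\begin{lemma}[\cite{LR}]\label{lem:LR}
For every $\eta>0$ there are $K$ and $s_0$ such that $\R(\mm{s,s,n})\le s^{1+\eta}n$ whenever $s\ge s_0$ and $n\ge s^K$.
\end{lemma}

\begin{proof}
Choose $q\ge3$ with $q^{\eta/2}\ge42$, and then choose $h\ge1$ with $(2qh+1)^2\,41^h\le42^h$. Put
\[
a=q^h,\qquad b=(q-1)^{2(q-1)h},\qquad S=\mm{a,a,b}.
\]
For $N=qh$, the tensor in \eqref{eq:sch} has $\binom{qh}{h}\ge a$ copies of $S$ among its direct summands. Also,
\[
\frac{(q^2+1)^q}{(q-1)^{2(q-1)}}=(q^2+1)\left(1+\frac{2q}{(q-1)^2}\right)^{q-1}\le2q^2\exp(3)\le41q^2.
\]
Hence $\R(S^{\oplus a})\le ar$, where $r=(2qh+1)^2\,41^h\,ab\le a^{1+\eta/2}b$.

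It follows that $(S^{\otimes(i+1)})^{\oplus a}=S^{\oplus a}\otimes S^{\otimes i}$ is a restriction of the direct sum of $r$ copies of $(S^{\otimes i})^{\oplus a}$. By induction,
\[
\R(\mm{a^i,a^i,b^i})\le\R\big((S^{\otimes i})^{\oplus a}\big)\le ar^i.
\]
Given $s\ge a$, take $i$ with $s\le a^i\le as$. Then $b^i\le s^K$ for $K=2\log_ab$. For $n\ge s^K$, splitting $[n]$ into blocks of size at most $b^i$ gives
\[
\R(\mm{s,s,n})\le\frac{2n}{b^i}\cdot ar^i\le2an\,(as)^{1+\eta/2},
\]
which is at most $s^{1+\eta}n$ once $s$ is large.
\end{proof}

We need a version of matrix multiplication with $d$ legs.

\begin{defn}
For positive integers $x,s,n$, let $\Phi_{x,s,n}$ be the tensor of order $d$ given by
\[
\Phi_{x,s,n}(M,Z,y^1,\dots,y^{p-1})=\sum_{z\in[x]}\ \sum_{\mathbf j\in[s]^{p-1}}M_{z,\mathbf j}\;Z_z\big(y^1_{j_1},\dots,y^{p-1}_{j_{p-1}}\big).
\]
Here $M$ is an array of scalars, $Z=(Z_1,\dots,Z_x)$ is a list of $(p-1)$-linear forms on $\F^n$, and each $y^i=(y^i_1,\dots,y^i_s)$ is a list of vectors in $\F^n$.
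\end{defn}

For $d=3$ this is $\mm{x,s,n}$. The leg $Z$ has dimension $xn^{p-1}$, and the rank of $\Phi_{x,s,n}$ turns out to be not much larger than that.

\begin{cor}\label{cor:phi}
For every $\eta>0$ there are $K\ge p$ and $s_0$ such that
\[
\R(\Phi_{x,s,n})\le(x+s^{p-1})\,s^{\eta}\,n^{p-1}
\]
for all $x\ge1$, $s\ge s_0$ and $n\ge s^K$.
\end{cor}

\begin{proof}
Write $\mm{s,s,n}=\sum_{l=1}^rf_l(m)\,g_l(\zeta)\,h_l(y)$ with $r=\R(\mm{s,s,n})$. Suppose first that $x=s^{p-1}$, and identify $[x]$ with $[s]^{p-1}$. We may then regard $M$ as an element of $(\F^{s\times s})^{\otimes(p-1)}$ and $Z$ as an element of $(\F^{s\times n})^{\otimes(p-1)}$. We claim that
\[
\Phi_{x,s,n}=\sum_{l_1,\dots,l_{p-1}\in[r]}(f_{l_1}\otimes\dots\otimes f_{l_{p-1}})(M)\;(g_{l_1}\otimes\dots\otimes g_{l_{p-1}})(Z)\;\prod_{i=1}^{p-1}h_{l_i}(y^i).
\]
Both sides are linear in $M$ and in $Z$. When $M=\bigotimes_im^i$ and $Z=\bigotimes_i\zeta^i$, both equal $\prod_i\mm{s,s,n}(m^i,\zeta^i,y^i)$, which proves the claim.

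For general $x$, splitting $[x]$ into blocks gives $\R(\Phi_{x,s,n})\le\lceil x/s^{p-1}\rceil\,r^{p-1}$. Now apply Lemma~\ref{lem:LR} with $\eta/(p-1)$ in place of $\eta$, increasing $K$ if necessary.
\end{proof}

\subsection{Counting Arguments}
All of our lower bounds come from the following standard count.

\begin{lemma}\label{lem:count}
If $\F$ is finite, then a proportion at most $|\F|^{-n}$ of the tensors of order $d$ and side $n$ are not typical. If $\F$ is infinite, then some nonzero polynomial vanishes on all those that are not typical. In particular, typical tensors exist for every $n$.
\end{lemma}

\begin{proof}
Let $r$ be the largest integer less than $n^{d-1}/d$. The tensors of rank at most $r$ form the image of a polynomial map $\F^{rdn}\to\F^{n^d}$, and $rdn\le n^d-n$. This proves the statement for finite fields. The $n^d$ coordinates of the map are polynomials in fewer than $n^d$ variables, so they are algebraically dependent over $\F$. This proves the statement for infinite fields.
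\end{proof}

\section{Proof of Main Results}\label{sec:main}

The main work is in Theorem~\ref{T2}, and we begin by describing the idea for $d=3$.

Write $T=\sum_{\alpha\in A}u_\alpha Q_\alpha(v,w)$, where the $Q_\alpha$ are bilinear forms on $\F^n$. For $s$ copies of $T$ we need the quantities $Q_\alpha(v_j,w_j)$ for all $\alpha\in A$ and $j\in[s]$. Suppose that we prepare $x$ linear forms on $\F^n$ whose coefficients depend linearly on $v_1,\dots,v_s$. By Corollary~\ref{cor:phi}, we may apply all of them to all of $w_1,\dots,w_s$, with arbitrary weights linear in $u$, at a total cost of about $xn$. The same holds with $v$ and $w$ exchanged. The obvious choice is to prepare every $Q_\alpha(v_j,\cdot)$, but this has $x=s|A|$ and saves nothing.

Instead we let the summands interact. We place $A$ in a lattice, assign a shift $\sigma_j$ to the $j$th summand, and prepare only the sums $Z_\beta=\sum_jQ_{\beta-\sigma_j}(v_j,\cdot)$. Then
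\[
Q_\alpha(v_j,w_j)=Z_{\alpha+\sigma_j}(w_j)-\sum_{j'\ne j}Q_{\alpha+\sigma_j-\sigma_{j'}}(v_{j'},w_j).
\]
Each cross term can be obtained from the other side, by preparing a form $Q_\gamma(\cdot,w_j)$. For a suitable choice of shifts, only a small fraction of the pairs $(j,\gamma)$ occur here, so both lists of prepared forms are short. In higher order we repeat the first step on $p-1$ legs, which confines the cross terms to a still smaller set.

The following definition records what is required of the shifts.

\begin{defn}\label{def:scheme}
An \emph{$s$-scheme} consists of a finite nonempty set $A\subseteq\Z^m$, shifts $\sigma_1,\dots,\sigma_s\in\Z^m$ and a set $C\subseteq[s]\times A$ with the following property. If $(j,\alpha)\in([s]\times A)\setminus C$ and $j_1,\dots,j_{p-1}\in[s]\setminus\{j\}$, and if the point
\[
\gamma=\alpha+\sum_{h=1}^{p-1}(\sigma_j-\sigma_{j_h})
\]
lies in $A$, then $(j,\gamma)\in C$. We put $B=\{\alpha+\sigma_j:\alpha\in A,\ j\in[s]\}$, and define the \emph{load} of the scheme to be $\lambda=(|B|+|C|)/|A|$.
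\end{defn}

Note that $\lambda\ge1$. The next proposition says that $s$ copies of any tensor cost roughly as much as $\lambda$ typical tensors.

\begin{prop}\label{prop:main}
For every $\eta>0$ there are $K$ and $s_0$ such that the following holds. Suppose that $s\ge s_0$, that $(A,\sigma,C)$ is an $s$-scheme of load $\lambda$, and that $n\ge\max\{|A|,s^K\}$. Then every tensor $T$ of order $d$ and side $n$ satisfies
\[
\R(T^{\oplus s})\le3p\,\lambda\,s^{\eta}\,n^p.
\]
\end{prop}

\begin{proof}
Take $K$ and $s_0$ from Corollary~\ref{cor:phi}. Let $t=\lceil n/|A|\rceil$. Replace $A$ by $A\times[t]\subseteq\Z^{m+1}$, each $\sigma_j$ by $(\sigma_j,0)$, and $C$ by $C\times[t]$. This gives an $s$-scheme with the same load, so we may assume that $n\le|A|\le2n$. In particular, $|B|,|C|\le2\lambda n$.

After padding the first leg with unused variables, we can write
\[
T=\sum_{\alpha\in A}u_\alpha\,Q_\alpha(v^1,\dots,v^p),\qquad
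T^{\oplus s}=\sum_{j\in[s]}\sum_{\alpha\in A}u_{j,\alpha}\,Q_\alpha(v^1_j,\dots,v^p_j),
\]
where each $Q_\alpha$ is a $p$-linear form on $\F^n$. Set $Q_\gamma=0$ for $\gamma\notin A$. The legs of $T^{\oplus s}$ are $u=(u_{j,\alpha})$ and $\mathbf v^i=(v^i_1,\dots,v^i_s)$ for $i\in[p]$.

For $i\in[p-1]$, for each lattice point $\beta$, and for $(j,\gamma)\in C$, define the $(p-1)$-linear forms
\[
Z^i_\beta=\sum_{l\in[s]}Q_{\beta-\sigma_l}(\,\cdot\,,\dots,\,\cdot\,,v^i_l,\,\cdot\,,\dots,\,\cdot\,),\qquad
Z^p_{(j,\gamma)}=Q_\gamma(\,\cdot\,,\dots,\,\cdot\,,v^p_j),
\]
where $v^i_l$ occupies the $i$th slot. We have $Z^i_\beta=0$ unless $\beta\in B$. Put $I_i=B$ for $i<p$ and $I_p=C$. For each $i\in[p]$, the list $(Z^i_z)_{z\in I_i}$ depends linearly on $\mathbf v^i$ and not at all on the other legs. By an \emph{entry of type $i$} we mean an expression
\begin{equation}\label{eq:entry}
Z^i_z\big(v^1_{l_1},\dots,v^{i-1}_{l_{i-1}},v^{i+1}_{l_{i+1}},\dots,v^p_{l_p}\big),\qquad z\in I_i,\quad l_h\in[s]\text{ for }h\ne i.
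\end{equation}

We claim that every $Q_\alpha(v^1_j,\dots,v^p_j)$ is an integer linear combination of entries. If $(j,\alpha)\in C$, it is itself an entry of type $p$. So fix $(j,\alpha)\in([s]\times A)\setminus C$. For $0\le i\le p-1$, let
\[
S_i=\sum_{j_1,\dots,j_i\in[s]\setminus\{j\}}Q_{\alpha+\sum_{h\le i}(\sigma_j-\sigma_{j_h})}\big(v^1_{j_1},\dots,v^i_{j_i},v^{i+1}_j,\dots,v^p_j\big).
\]
Thus $S_0$ is the quantity we want. For $i\ge1$, allowing $j_i=j$ in the sum defining $S_i$ adds exactly the terms of $S_{i-1}$. Summing over $j_i\in[s]$ first, we obtain
\[
S_{i-1}+S_i=\sum_{j_1,\dots,j_{i-1}\in[s]\setminus\{j\}}Z^i_{\alpha+\sigma_j+\sum_{h<i}(\sigma_j-\sigma_{j_h})}\big(v^1_{j_1},\dots,v^{i-1}_{j_{i-1}},v^{i+1}_j,\dots,v^p_j\big),
\]
which is a sum of entries of type $i$. Each nonzero term of $S_{p-1}$ has the form $Q_\gamma(v^1_{j_1},\dots,v^{p-1}_{j_{p-1}},v^p_j)$ with $\gamma\in A$ as in Definition~\ref{def:scheme}. Hence $(j,\gamma)\in C$, and the term is an entry of type $p$. The claim now follows from the identity
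\[
S_0=\sum_{i=1}^{p-1}(-1)^{i-1}(S_{i-1}+S_i)+(-1)^{p-1}S_{p-1}.
\]

Multiply the expression for $Q_\alpha(v^1_j,\dots,v^p_j)$ by $u_{j,\alpha}$, sum over $j$ and $\alpha$, and collect the entries by type. This gives $T^{\oplus s}=U_1+\dots+U_p$, where $U_i$ is a combination of the entries \eqref{eq:entry} whose coefficients are linear forms in $u$. Either $U_i=0$, or $U_i$ is a restriction of $\Phi_{|I_i|,s,n}$. Indeed, the array $M$ of coefficients is linear in $u$, the list $Z$ is linear in $\mathbf v^i$, and $y^1,\dots,y^{p-1}$ are the legs $\mathbf v^h$ with $h\ne i$. Since $s^{p-1}\le n\le\lambda n$, Corollary~\ref{cor:phi} gives
\[
\R(U_i)\le(2\lambda n+s^{p-1})\,s^\eta\,n^{p-1}\le3\lambda\,s^\eta\,n^p.
\]
Summing over $i\in[p]$ completes the proof.
\end{proof}

It remains to find schemes of small load. We prove Theorem~\ref{T2} first, since Theorem~\ref{T1} is a consequence of it.

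\begin{proof}[Proof of Theorem~\ref{T2}]
Let $k=\lfloor s^{1-1/p}\rfloor$, and take $s$ large enough that $k\ge p$. Let $\sigma_1,\dots,\sigma_s$ be the standard basis of $\Z^s$, and put
\[
A=\{\alpha\in\Z_{\ge0}^s:\alpha_1+\dots+\alpha_s=k\},\qquad
C=\{(j,\gamma)\in[s]\times A:\gamma_j\ge p-1\}.
\]
The point $\gamma$ in Definition~\ref{def:scheme} has $\gamma_j=\alpha_j+p-1\ge p-1$, so this is an $s$-scheme.

To bound its load, let $a_i=\binom{i+s-1}{i}$ be the number of vectors in $\Z_{\ge0}^s$ with sum $i$. Then
\[
|A|=a_k,\qquad|B|=a_{k+1},\qquad|C|=s\,a_{k-p+1}.
\]
We have $a_{i-1}/a_i=i/(i+s-1)$, which is at most $k/s$ for $1\le i\le k$. Therefore
\[
\frac{|B|}{|A|}=\frac{k+s}{k+1}\le2s^{1/p}\qquad\text{and}\qquad
\frac{|C|}{|A|}\le s\left(\frac ks\right)^{p-1}\le s^{1/p}.
\]
Thus $\lambda\le3s^{1/p}$. Apply Proposition~\ref{prop:main} with $\eta=\e/2$. For $s$ large and $n\ge\max\{a_k,s^K\}$, it gives
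\[
\R(T^{\oplus s})\le9p\,s^{1/p+\e/2}\,n^p\le s^{1/p+\e}\cdot\frac{n^p}{d}.
\]
The final assertion of the theorem follows from the definition of a typical tensor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Choose $\e'>0$ with $2^{1/p+\e'}\le2^{1/p}+2\e$. Let $s=2^h$ and $n$ be large enough for Theorem~\ref{T2} to apply with $\e'$. By Lemma~\ref{lem:count}, there is a typical tensor $T$ of side $n$. Then
\[
\prod_{i=0}^{h-1}\frac{\R(T^{\oplus2^{i+1}})}{\R(T^{\oplus2^i})}=\frac{\R(T^{\oplus s})}{\R(T)}\le\big(2^{1/p+\e'}\big)^h,
\]
so the factor with some index $i$ is at most $2^{1/p+\e'}$. The tensors $T_1=T_2=T^{\oplus2^i}$ satisfy the required inequality. Their rank is at least $n^p/d$, and $n$ can be taken as large as we please.
\end{proof}

The scheme above has $|A|$ superpolynomial in $s$. For Theorem~\ref{T3} we use a scheme with a larger load, but with $|A|$ polynomial in $s$.

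\begin{proof}[Proof of Theorem~\ref{T3}]
Take $K$ and $s_0$ from Proposition~\ref{prop:main} with $\eta=2^{-12}$. For large $n$, put
\[
m=\left\lfloor\frac{\ln n}{K+4}\right\rfloor,\qquad s=\lceil\exp(m/8)\rceil.
\]
Then $s_0\le s\le\exp(m/4)\le n$.

By Hoeffding's inequality, at most $2^m\exp(-m/8)$ points of $\{-1,1\}^m$ lie at Hamming distance less than $m/4$ from a given point. We can therefore choose $\sigma_1,\dots,\sigma_s\in\{-1,1\}^m$ greedily, with pairwise Hamming distances at least $m/4$. In terms of the dot product, this says that
\[
\sigma_j\cdot(\sigma_j-\sigma_{j'})\ge m/2\qquad\text{for all }j\ne j'.
\]
Let
\[
A=\{-16,\dots,16\}^m,\qquad C=\{(j,\alpha)\in[s]\times A:|\sigma_j\cdot\alpha|\ge m/4\}.
\]
If $(j,\alpha)\notin C$, then the point $\gamma$ in Definition~\ref{def:scheme} satisfies
\[
\sigma_j\cdot\gamma>-m/4+(p-1)m/2\ge m/4.
\]
Hence we have an $s$-scheme.

Since $B\subseteq\{-17,\dots,17\}^m$, we have
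\[
\frac{|B|}{|A|}\le\left(\frac{35}{33}\right)^m\le\exp(m/16)\le s\exp(-m/16).
\]
For fixed $j$ and uniformly random $\alpha\in A$, the quantity $\sigma_j\cdot\alpha$ is a sum of $m$ independent variables with mean zero and values in $[-16,16]$. Hoeffding's inequality gives $|C|/|A|\le2s\exp(-2^{-13}m)$. Altogether,
\[
\lambda\le3s\exp(-2^{-13}m).
\]
Our choice of $m$ ensures that $|A|\le\exp(4m)\le n$ and $s^K\le n$. Moreover, $s^\eta\le\exp(2^{-14}m)$. Proposition~\ref{prop:main} now gives
\[
\R(T^{\oplus s})\le9p\,s\exp(-2^{-14}m)\,n^p.
\]
For large $n$ this is at most $s\,n^{p-\delta}$, where $\delta=2^{-15}/(K+4)$.
\end{proof}

Finally, we transfer the bounds to the other three measures.

\begin{proof}[Proof of Theorem~\ref{T4}]
We show that in each case there is a constant $c=c(d)$ with the following property. For every $n$ there are an object $X$ and a tensor $T$ of order $d$ and side $n$ such that
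\begin{equation}\label{eq:transfer}
\mu(X)\ge n^p/c\qquad\text{and}\qquad\mu(X^{\oplus s})\le c\,\R(T^{\oplus s})\quad\text{for all }s.
\end{equation}

(a) Let $X=T$ be typical. A rank decomposition is a computation of the permitted kind, so $\mc\le\R$. The part of a product $\ell(u,v)\ell'(u,v)$ that is bilinear in $u$ and $v$ is a sum of two products of a form in $u$ with a form in $v$, so $\R\le2\mc$. These two inequalities give \eqref{eq:transfer}.

(b) Let $X=T$ be a tensor on which the polynomial from Lemma~\ref{lem:count} does not vanish. Then $T$ is not a limit of tensors of rank less than $n^p/d$, which gives the lower bound. The upper bound holds because border rank is at most rank.

(c) The forms of degree $d$ in $n$ variables make up a space of dimension at least $n^d/d!$. The sums of $r$ powers of linear forms depend on $rn$ parameters, so some form $X$ has Waring rank at least $n^p/d!$. Let $T$ be the symmetric tensor with $T(x,\dots,x)=X(x)$. Then $X^{\oplus s}$ is a sum of $\R(T^{\oplus s})$ products of $d$ linear forms. By polarization, each such product has Waring rank at most $2^d$.

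Now apply Theorem~\ref{T2} with $\e/2$ in place of $\e$. Together with \eqref{eq:transfer}, it gives
\[
\mu(X^{\oplus s})\le c^2s^{1/p+\e/2}\mu(X)\le s^{1/p+\e}\mu(X)
\]
whenever $s$ is large and $n$ is large in terms of $s$. This is the first assertion. Each of the three measures satisfies $\mu(X^{\oplus t})\ge\mu(X)$ for $t\ge1$, so the second assertion follows exactly as in the proof of Theorem~\ref{T1}.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}

The upper bounds in Theorems~\ref{T2} and \ref{T3} are constructive and apply to every tensor. The only non-explicit step in our counterexamples is the choice of a typical tensor, for which a random choice suffices. In the proof of Theorem~\ref{T1} we also do not identify the doubling step at which the saving occurs. We have not tried to keep the dimensions small.

Fast matrix multiplication is essential to the argument, although order three does not need the full strength of Lemma~\ref{lem:LR}. Square matrix multiplication with exponent $\omega$ gives $\R(T^{\oplus s})\le s^{\omega-3/2+o(1)}n^2$ by the same proof. Thus any bound $\omega<5/2$ is enough to refute \eqref{eq:weak} for $d=3$.

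\bigskip

Theorem~\ref{T1} and \eqref{eq:trivial} show that the infimum of $\R(T_1\oplus T_2)/(\R(T_1)+\R(T_2))$ over tensors of all orders is exactly $\frac12$. We have not determined this infimum in any fixed order. For $d=3$ it lies between $\frac12$ and $1/\sqrt2$.

\begin{question}
Is it true that for every $\e>0$ there are nonzero tensors $T_1,T_2$ of order three with $\R(T_1\oplus T_2)\le(\frac12+\e)(\R(T_1)+\R(T_2))$?
\end{question}

By subadditivity, the \emph{amortized rank} $\lim_{s\to\infty}\R(T^{\oplus s})/s$ exists and equals $\inf_s\R(T^{\oplus s})/s$. Theorem~\ref{T3} shows that it is at most $n^{2-\delta}$ for every tensor of order three and large side $n$, whereas the rank is typically at least $n^2/3$.

\begin{question}
What is the infimum of the exponents $\theta$ such that every tensor of order three and side $n$ has amortized rank $O(n^\theta)$?
\end{question}

The induction in the proof of Lemma~\ref{lem:LR} shows that any such $\theta$ also bounds the asymptotic rank $\lim_{i\to\infty}\R(T^{\otimes i})^{1/i}$ by $O(n^\theta)$. For asymptotic rank, Strassen \cite{Str88} proved the bound $n^{2\omega/3}$. It would be interesting to know whether the same exponent can be achieved for direct sums.

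\end{document}
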